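\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HM}{HM}
\DeclareMathOperator{\el}{el}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
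\newcommand{\A}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Om}{\Omega}

\title{Duality for Finite Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nilpotent space of finite type can be recovered, rationally or $p$-adically, from its maps to Eilenberg--Mac Lane spaces. We show that for finite complexes a single finite complex can replace all of these targets.

Let $X$ be a simply connected finite complex with non-zero reduced mod $p$ homology, for instance $S^2$. After $p$-completion, every finite complex $K$ is the space of maps $\Map(K,X)\to X$ which commute coherently with all operations $X^n\to X$. The same holds integrally, for all nilpotent $K$, if and only if $X$ is rationally hyperbolic. Both results come from a rigidity theorem for homotopy monoidal functors. That theorem also factors every map of $p$-complete finite complexes as a tower of principal fibrations whose fibers are iterated loop spaces of $X$.
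\end{abstract}

\section{Introduction}
A finite set can be recovered from its maps to $\{0,1\}$, provided one remembers the Boolean operations on these maps. The theorems of Sullivan \cite{Sul} and Mandell \cite{Man1} have a similar form, with the Eilenberg--Mac Lane spaces in place of $\{0,1\}$. These are natural targets, since a nilpotent space is assembled from them by its Postnikov tower. A finite complex such as $S^2$ looks like a poor substitute. It has cohomology in finitely many degrees, and for large $n$ all maps $S^n\to S^2$ have finite order and vanish on reduced homology. Nevertheless, we will see that the $p$-complete $S^n$ is determined by these maps, once the operations on them are taken into account.

Limits, colimits, fibers and spaces of natural transformations are always meant in the homotopy coherent sense. The following is the usual notion of a homotopy algebra over an algebraic theory (cf.\ \cite{Bad}, \cite[\S5.5.8]{HTT}).

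\begin{defn}\label{algebra}
For a space $X$, let $\cT_X$ be the full subcategory of the $\infty$-category $\cS$ of spaces on the powers $X^n$, $n\geq0$. An \emph{$X$-algebra} is a functor $\cT_X\to\cS$ which preserves finite products. Each space $K$ defines an $X$-algebra $X^K=\Map(K,-)$, and we write $X$ for the algebra defined by a point. We call $K$ \emph{$X$-reflexive} if the evaluation map to the space of algebra maps
$$K\longrightarrow \Alg_X(X^K,X)\simeq\lim_{K\to X^n}X^n$$
is an equivalence.
\end{defn}

\begin{remarks}\label{first remarks}\leavevmode
\begin{enumerate}[(a)]
\item For any spaces $K,K'$ we have $\Alg_X(X^K,X^{K'})\simeq\Map(K',\Alg_X(X^K,X))$. Hence $K\mapsto X^K$ is fully faithful on $X$-reflexive spaces.
\item The $f$-local spaces, for a map $f$, are closed under limits \cite{Far}. So if $X$ is $f$-local, then so is every $X$-reflexive space.
\end{enumerate}
\end{remarks}

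\begin{example}\label{aspherical}
If $X$ is aspherical, then every limit of powers of $X$ has aspherical components. In particular $S^2$ is not $S^1$-reflexive.
\end{example}

\begin{example}\label{miller example}
If $X$ is a finite complex, then $X^{B\Z/p}\simeq X$ by Miller's theorem \cite{Mil}. Thus $B\Z/p$ is not $X$-reflexive, and one cannot approach the reflexivity of a space through its Postnikov tower.
\end{example}

\subsection*{Main results}
Fix a prime $p$, and write $K_p$ for the $p$-completion of a finite complex $K$.

\begin{thma}
Let $X$ be a simply connected finite complex with $\widetilde H_*(X;\Fp)\neq0$. For every finite complex $K$ there is a natural equivalence
$$K_p\simeq\Alg_{X_p}\big((X_p)^K,X_p\big).$$
In particular, the $p$-completions of nilpotent finite complexes are $X_p$-reflexive, and they embed contravariantly and fully faithfully in $X_p$-algebras.
\end{thma}

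Over the integers there is exactly one obstruction. Recall that a simply connected finite complex $X$ is \emph{rationally hyperbolic} if $\pi_*X\otimes\Q$ is infinite dimensional. Examples are $S^2\vee S^2$ and the K3 surface.

\begin{thmb}
Let $X$ be a simply connected finite complex. Every nilpotent finite complex is $X$-reflexive if and only if $X$ is rationally hyperbolic.
\end{thmb}

Thus $K\mapsto\Map(K,S^2\vee S^2)$ retains the integral homotopy types of all nilpotent finite complexes, together with all mapping spaces between them.

The proofs are about functors. Following Prezma \cite{Pre}, a homotopy functor is \emph{homotopy monoidal} (HM) if it preserves finite products, including the empty one. Localizations, completions and the functors $\Map(A,-)$ are examples. Prezma showed that HM functors preserve homotopy normal maps, and deduced the theorem of Dwyer and Farjoun \cite{DF} on localizations of principal fibrations. We show that preserving products also ties together the values of a functor on different finite complexes.

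\begin{thmc}
Let $X$ be as in theorem A, and let $u:L\to L'$ be a natural transformation of HM functors from finite complexes to spaces. Suppose that $\pi_jL(X)\to\pi_jL'(X)$ is bijective for all large $j$. Then
$$u^*:\Nat(L',(-)_p)\longrightarrow\Nat(L,(-)_p)$$
is an equivalence.
\end{thmc}

The proof has two parts. In \S\ref{operations} we show that a map $S^N\to F$ to a finite complex which is non-zero in mod $p$ homology induces an essential map $\Map_*(F,X_p)\to\Om^NX_p$. This uses the Sullivan conjecture and the nilpotence and periodicity theorems. In \S\ref{cochains} we attach a $p$-profinite space to each HM functor, and show that its cohomology classes are carried by finite complexes. The two parts are combined in \S\ref{rigidity}, which also contains an integral version. Theorems A and B follow in \S\ref{duality}.

In \S\ref{towers} we obtain an analogue of the Moore--Postnikov tower.

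\begin{thmd}
Let $X$ be as in theorem A, and let $K'\to K$ be a map of finite complexes. Then $K'_p\to K_p$ is the limit of a tower
$$\cdots\to Z_2\to Z_1\to Z_0=K_p$$
in which each $Z_{i+1}$ is the fiber of a map $Z_i\to\Om^{j_i}X_p$. If $X$ is rationally hyperbolic and $K,K'$ are nilpotent, the same holds without completion.
\end{thmd}

For a pointed map, this exhibits $\Om K'_p\to\Om K_p$ as the limit of a descending chain of homotopy normal maps, whose quotients are unions of components of iterated loop spaces of $X_p$.

The closest earlier work is that of Strom. Building on a result of Hopkins, he showed that nilpotent finite complexes can be obtained from wedges of spheres of all dimensions by iterating limits and extensions by fibrations \cite{St1}. For nullifications, he showed that the spheres $S^{nk+1}$, with $k$ fixed and $n$ large, suffice to test all simply connected finite complexes \cite{St2}. These results use infinitely many generators, and do not give a canonical limit or a fully faithful functor. Canonical reconstructions from Eilenberg--Mac Lane spaces are studied in \cite{BS} and \cite{FI}. A stable counterpart of theorem A is the fact that $p$-complete finite spectra are local with respect to any non-zero $p$-local finite spectrum (see \cite{Hov}).

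\section{Preliminaries}
We use the language of $\infty$-categories \cite{HTT}. Finite complexes may be empty or disconnected, but nilpotent spaces are connected. A \emph{torsion complex} is a pointed simply connected finite complex whose reduced integral homology groups are finite $p$-groups. Such a complex is $p$-complete.

A space is \emph{$p$-finite} if it has finitely many components and finitely many non-zero homotopy groups, all of them finite $p$-groups. Let $\cP$ be the $\infty$-category of \emph{$p$-profinite spaces}, i.e.\ of pro-objects in $p$-finite spaces. It has all small limits and colimits. The functor $|Z|=\Map(*,Z)$ has a left adjoint $A\mapsto\widehat A$, which preserves mod $p$ cohomology. We set $A_p=|\widehat A|$. For a complex of finite type this is the Bousfield--Kan completion \cite{BK}.

For $Z=\{Z_i\}$ in $\cP$, let $C^*(Z)=\colim C^*(Z_i;\Fp)$. We use three standard facts (see \cite[\S3]{DAG} and \cite{Mor}).
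\begin{enumerate}[(P1)]
\item A map in $\cP$ which induces an isomorphism on cohomology is an equivalence.
\item The functor $C^*$ takes small limits to colimits of $E_\infty$-algebras over $\Fp$.
\item For pointed $Z$, one has $\pi_n|Z|=\lim\pi_nZ_i$.
\end{enumerate}
For finite limits of $p$-finite spaces, (P2) is the Eilenberg--Moore theorem \cite{Dw}. The general case follows formally by passing to pro-objects.

We need the following form of the Hurewicz theorem.

\begin{lem}\label{hurewicz}
Let $Q\in\cP$ be pointed, with $\widetilde H^i(Q)=0$ for $i<n$, and let $c\in\widetilde H^n(Q)$ be non-zero. Then there is a pointed map $\sigma:S^n\to|Q|$ with $\sigma^*c\neq0$.
\end{lem}
\begin{proof}
Write $Q=\{Q_i\}$ with $Q_i$ pointed. Suppose first that $n\geq1$. If $T$ is a pointed $p$-finite space without homotopy in degrees $\geq n$, then $\Map_*(Q,T)\simeq*$, by induction on a refinement of the Postnikov tower of $T$. So the pro-object of Postnikov sections $\{P_{n-1}Q_i\}$ is trivial, and we may replace each $Q_i$ by its $(n-1)$-connected cover.

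Now, for any $n\geq0$, represent $c$ on some $Q_i$. For each later index $j$, the set of elements of $\pi_nQ_j$ on which $c$ is non-zero is finite and non-empty. The limit of these sets is non-empty, and (P3) gives $\sigma$.
\end{proof}

The remaining results that we quote are deeper. The first is the Sullivan conjecture, in the form which allows any fundamental group.

\begin{thm}[\cite{Mil}, \cite{Car}, \cite{Lan}]\label{sullivan}
If $X$ is a pointed finite complex, then $\Map_*(B\Z/p,X_p)\simeq*$.
\end{thm}

\begin{thm}[\cite{McG}]\label{mcgibbon}
If $E$ is a connected infinite loop space with torsion fundamental group, then the $p$-completion of the $B\Z/p$-nullification of $E$ is contractible.
\end{thm}

Let $K(n)$ be Morava $K$-theory at $p$, with $K(0)=H\Q$ and $K(\infty)=H\Fp$. The \emph{type} of a non-zero $p$-local finite spectrum $V$ is the least $n$ with $K(n)_*V\neq0$.

\begin{thm}[\cite{Mit}, \cite{HS}]\label{hopkins smith}
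The following hold for $p$-local finite spectra.
\begin{enumerate}[\upshape(a)]
\item Every type occurs. A thick subcategory which contains a spectrum of type $n$ contains all spectra of type $\geq n$.
\item A spectrum $V$ of type $n\geq1$ has a self-map $\Sigma^dV\to V$, with $d>0$, whose cofiber has type $n+1$.
\item If a map is zero on $K(n)_*$ for all $0\leq n\leq\infty$, then some smash power of it is null.
\end{enumerate}
\end{thm}

\section{Homotopy operations on a finite complex}\label{operations}

\begin{defn}
A \emph{test complex} (at $p$) is a pointed finite complex $X$ with $\pi_jX_p\neq0$ for some $j\geq2$.
\end{defn}

A simply connected finite complex is a test complex if and only if its reduced mod $p$ homology is non-zero. When $V$ is a Moore space, the next lemma is a form of the theorem of McGibbon and Neisendorfer \cite{MN}, and the last paragraph of the proof follows their argument.

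\begin{lem}\label{no finite acyclic}
Let $X$ be a test complex and let $V$ be a non-contractible torsion complex. Then $[\Sigma^jV,X_p]\neq0$ for infinitely many $j$.
\end{lem}
\begin{proof}
Put $Y=X_p$. Let $\mathcal C$ consist of the shifts of suspension spectra of those torsion complexes $V$ for which $[\Sigma^jV,Y]=0$ for all large $j$. Maps, homotopies and cofiber sequences of finite spectra are realized by spaces after finitely many suspensions. Hence this condition depends only on the spectrum, and $\mathcal C$ is thick. Suppose that $\mathcal C$ has a non-zero object, and let $n\geq1$ be the least type occurring in it. By theorem \ref{hopkins smith}(a), it contains all spectra of type $n$.

Suppose $n\geq2$. Choose a torsion complex $V$ of type $n-1$ with a map $v:\Sigma^dV\to V$, $d>0$, whose cofiber has type $n$. After suspending, we may assume that $V$ is a double suspension whose identity has $p$-power order, and that
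$$v^*:E:=\Map_*(V,Y)\longrightarrow\Om^dE$$
is an equivalence. The base component $E_0$ is then an infinite loop space. Its homotopy groups are annihilated by a power of $p$, so it is $p$-complete. It is $B\Z/p$-null by theorem \ref{sullivan} and adjunction. Theorem \ref{mcgibbon} gives $E_0\simeq*$. Thus $V\in\mathcal C$, contradicting the choice of $n$.

So $n=1$, and the mod $p$ Moore spectrum lies in $\mathcal C$. For large $j$, multiplication by $p$ is then invertible on the abelian pro-$p$ group $\pi_jY$, which must vanish. Let $\pi=\pi_rY$ be the last non-zero homotopy group, so that $r\geq2$. The universal cover of the base component of $\Om^{r-2}Y$ is $K(\pi,2)$. Hence $\Map_*(B\Z/p,K(\pi,2))$ is a union of components of the contractible space $\Map_*(B\Z/p,\Om^{r-2}Y)$. But its set of components is $H^2(B\Z/p;\pi)=\pi/p\pi$, which is non-zero since $\pi$ is a non-zero abelian pro-$p$ group.
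\end{proof}

\begin{prop}\label{essential}
Let $X$ be a test complex, $F$ a pointed finite complex, and $\alpha:S^N\to F$ a pointed map which is non-zero on reduced mod $p$ homology. Then
$$\alpha^*:\Map_*(F,X_p)\longrightarrow\Om^NX_p$$
is not null-homotopic.
\end{prop}
\begin{proof}
Form the cofiber sequence
$$S^N\xrightarrow{\ \alpha\ }F\longrightarrow C\xrightarrow{\ q\ }S^{N+1},$$
and suppose that $\alpha^*$ is null. For every pointed space $D$, the map $[\Sigma F\wedge D,X_p]\to[S^{N+1}\wedge D,X_p]$ is then trivial. By exactness, an essential map $S^{N+1}\wedge D\to X_p$ remains essential after composition with $q\wedge D$. The map $q^{\wedge r}\wedge D$ is a composite of $r$ maps of this form. So for all $r$ and $D$,
\begin{equation}\label{kernel}
(q^{\wedge r}\wedge D)^*:[S^{r(N+1)}\wedge D,X_p]\longrightarrow[C^{\wedge r}\wedge D,X_p]
\end{equation}
has trivial kernel.

On the other hand, $q$ is zero on reduced mod $p$ homology, since $\alpha$ is injective on it. By the Atiyah--Hirzebruch spectral sequence, $q$ is also zero on $K(i)_*$ whenever $2p^i-2$ exceeds both $\dim C$ and $N+1$. Choose a non-contractible torsion complex $V$ which is $K(i)$-acyclic for the finitely many other $i$. By theorem \ref{hopkins smith}(c), some $q^{\wedge r}\wedge V^{\wedge r}$ is stably null. Hence $q^{\wedge r}\wedge\Sigma^jV^{\wedge r}$ is null for all large $j$. Taking $D=\Sigma^jV^{\wedge r}$ in \eqref{kernel}, we find that $[\Sigma^jV^{\wedge r},X_p]=0$ for all large $j$. This contradicts lemma \ref{no finite acyclic}.
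\end{proof}

\section{The cochains of a homotopy monoidal functor}\label{cochains}

\subsection{Definition and basic properties}
Let $\cF\subset\cS$ be the full subcategory of finite complexes, and let $\cF_p\subset\cP$ be the full subcategory on their completions. We name the objects of both by finite complexes, so that
$$\cF(K,F)=\Map(K,F),\qquad\cF_p(K,F)=\Map(K,F_p).$$
By (P1) and the K\"unneth theorem, the functors $\cF\to\cF_p\to\cP$ preserve finite products. From now on $\cT$ denotes either $\cF$ or $\cF_p$.

\begin{defn}
$\HM(\cT)$ is the $\infty$-category of functors $\cT\to\cS$ which preserve finite products. For $K\in\cT$ we write $h_K=\cT(K,-)$.
\end{defn}

By \cite[\S5.5.8]{HTT}, $\HM(\cT)$ is presentable, sifted colimits in it are computed pointwise, and $h_K\sqcup h_{K'}\simeq h_{K\times K'}$. The functor $h_*$ is initial. For $L\in\HM(\cT)$, the category $\el L$ of pairs $(K,x\in L(K))$ has finite products. Therefore the canonical presentation
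\begin{equation}\label{presentation}
L\simeq\colim_{(K,x)\in(\el L)^{op}}h_K
\end{equation}
is a \emph{sifted} colimit. This is the way in which the HM property enters the proof.

\begin{defn}
For $L\in\HM(\cT)$, let
$$\Spec L=\lim_{\el L}\widehat K\in\cP,\qquad C^*(L;k)=\colim_{(\el L)^{op}}C^*(K;k).$$
Here $k=\Fp$, or else $k=\Q$ and $\cT=\cF$. The colimit is taken in $E_\infty$-algebras over $k$. Being sifted, it is also the colimit of the underlying spectra.
\end{defn}

By \eqref{presentation} and (P2),
\begin{equation}\label{points}
|\Spec L|\simeq\Nat(L,(-)_p),\qquad C^*(\Spec L)\simeq C^*(L;\Fp).
\end{equation}
For an arbitrary space $Y$, put
$$L^{\Fp}(Y)=\Map_\cP(\Spec L,\widehat Y),\qquad L^{\Q}(Y)=\Map_{E_\infty}\big(C^*(Y;\Q),C^*(L;\Q)\big).$$
The structure maps of the limit and of the colimit give a map $\eta:L(F)\to L^k(F)$, natural in $L$ and in $F\in\cT$. Evaluation on the fundamental class identifies $L^k(K(k,r))$, for $r\geq1$, with the $r$-th space of the spectrum $C^*(L;k)$. For $k=\Fp$ this follows from \eqref{points}. For $k=\Q$ it holds because $C^*(K(\Q,r);\Q)$ is free on that class.

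\begin{notation}\label{fibers}
Let $u:L\to L'$ be a map in $\HM(\cT)$. As $L(*)\simeq L'(*)\simeq*$, both functors take pointed objects to pointed spaces. For pointed $F\in\cT$ and pointed $Y\in\cS$, we denote by $\Phi(F)$, $\Phi^k(Y)$ and $I$ the fibers of
$$L(F)\to L'(F),\qquad L^k(Y)\to L'^k(Y),\qquad C^*(L;k)\to C^*(L';k)$$
respectively. Thus there is a natural map $\eta:\Phi(F)\to\Phi^k(F)$, and
$$\pi_m\Phi^k(K(k,m+n))=H^n(I).$$
\end{notation}

\subsection{Finite representatives}
A cohomology class of a space need not come from a finite complex, even after suspension, as example \ref{miller example} shows. For HM functors it always does.

\begin{prop}\label{representatives}
Let $c\in H^n(I)$. For all sufficiently large $m$ there are a pointed finite complex $F$, a pointed map $\xi:F\to K(k,m+n)$ and an element $x\in\pi_m\Phi(F)$ with $\xi_*\eta(x)=c$. If $k=\Fp$, then $F$ can be taken to be a torsion complex. If $k=\Q$ and $m+n$ is odd, then $F$ can be taken to be $S^{m+n}$.
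\end{prop}
\begin{proof}
For a pointed space $Y$, let $\overline L(Y)=\colim_{F\to Y}L(F)$, the colimit being over the filtered category of pointed finite complexes over $Y$. Define $\overline{L'}$ and $\overline\Phi$ in the same way. These functors preserve the point and filtered colimits, and $\overline\Phi$ is the fiber of $\overline L\to\overline{L'}$. The map $\eta$ extends to $\overline L\to L^k$. Applying this to the spaces $K(k,r)\simeq\Om K(k,r+1)$, $r\geq2$, we obtain a map of prespectra
\begin{equation}\label{prespectra}
\{\overline L(K(k,r))\}_r\longrightarrow\{L^k(K(k,r))\}_r=C^*(L;k).
\end{equation}
We claim that it is a stable equivalence.

The spectrum associated to the source is $\colim_r\Sigma^{-r}\Sigma^\infty\overline L(K(k,r))$. It commutes with sifted colimits in $L$, because these are computed pointwise and their indexing categories are weakly contractible. The target takes \eqref{presentation} to a colimit of spectra by definition. We may therefore assume that $L=h_K$.

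If $\cT=\cF$, then $\overline L(Y)\simeq\Map(K,Y)$ by compactness of $K$, and \eqref{prespectra} is a levelwise equivalence. Let $\cT=\cF_p$. The reduced homology groups of $K(\Fp,r)$ are finite $p$-groups, so a homology decomposition \cite[\S4.H]{Hat} writes this space as a sequential colimit of torsion complexes $F_j$. As these are $p$-complete,
$$\overline L(K(\Fp,r))\simeq\colim_j\Map(K,F_j)\simeq\Map(K,K(\Fp,r)).$$
This proves the claim.

The claim for $L$ and $L'$, together with the five lemma, gives an isomorphism
$$\colim_m\pi_m\overline\Phi(K(k,m+n))\longrightarrow H^n(I).$$
So for all large $m$ the class $c$ comes from $\pi_m\overline\Phi(K(k,m+n))$. It then comes from a finite stage in any presentation of $K(k,m+n)$ as a sequential colimit of finite complexes. For $k=\Fp$ we use the $F_j$ above. For $k=\Q$ and $m+n$ odd we use a telescope of self-maps of $S^{m+n}$.
\end{proof}

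\section{Rigidity}\label{rigidity}

\begin{defn}
Let $X$ be a pointed finite complex. A map $u:L\to L'$ in $\HM(\cT)$ is an \emph{$X$-equivalence} if $\pi_jL(X)\to\pi_jL'(X)$ is bijective for all large $j$. Equivalently, $\Om^m\Phi(X)\simeq*$ for all large $m$.
\end{defn}

\subsection{Rigidity at a prime}
In view of \eqref{points}, the following contains theorem C.

\begin{thm}\label{p rigidity}
Let $X$ be a test complex, which is simply connected if $\cT=\cF$. Every $X$-equivalence $u:L\to L'$ induces an equivalence $\Spec L'\to\Spec L$.
\end{thm}
\begin{proof}
We use notation \ref{fibers} with $k=\Fp$. Let $Q$ be the cofiber of $\Spec L'\to\Spec L$ in $\cP$. Then
$$\widetilde H^*(Q)=H^*(I),\qquad\Phi^{\Fp}(Y)\simeq\Map_*(Q,\widehat Y).$$
Suppose that the conclusion fails. By (P1) there is a least $n\geq0$ with $\widetilde H^n(Q)\neq0$. Choose a non-zero $c\in\widetilde H^n(Q)$, and choose $\sigma:S^n\to|Q|$ as in lemma \ref{hurewicz}. We obtain a natural transformation
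$$\theta:\Phi(T)\xrightarrow{\ \eta\ }\Map_*(Q,\widehat T)\xrightarrow{\ \sigma^*\ }\Om^nT_p$$
of functors of the pointed object $T\in\cT$.

Apply proposition \ref{representatives} to $c$, with $m$ so large that $\Om^m\Phi(X)\simeq*$, and put $N=m+n$. We get a torsion complex $F$, a map $\xi:F\to K(\Fp,N)$ and an element $x\in\pi_m\Phi(F)$. Let
$$\alpha=\theta(x)\in\pi_NF_p=\pi_NF.$$
The composite $\xi\alpha\in\pi_NK(\Fp,N)$ equals $\sigma^*c$ up to sign. So $\alpha$ is non-zero on mod $p$ homology.

By naturality of $\theta$, the following square commutes.
$$\xymatrix@C=4pc{\cT_*(F,X)\ar[r]^{g\mapsto\Phi(g)x}\ar[d]&\Om^m\Phi(X)\ar[d]^{\Om^m\theta}\\
\Map_*(F,X_p)\ar[r]^{\alpha^*}&\Om^NX_p}$$
The left-hand map is an equivalence. For $\cT=\cF_p$ this holds by definition. For $\cT=\cF$ it follows by obstruction theory, since $F$ is a torsion complex and the homotopy groups of the fiber of $X\to X_p$ are uniquely $p$-divisible. The upper right corner is contractible, so $\alpha^*$ is null. This contradicts proposition \ref{essential}.
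\end{proof}

\subsection{Rigidity over the integers}
In this subsection $\cT=\cF$. The algebra $C^*(L;\Q)$ may have cohomology in negative degrees, so there is no Hurewicz theorem to appeal to. In its place we use the fact that looping a rational algebra makes its multiplication trivial.

\begin{prop}\label{rational rigidity}
Let $X$ be a rationally hyperbolic simply connected finite complex. Every $X$-equivalence $u:L\to L'$ induces an equivalence $C^*(L;\Q)\to C^*(L';\Q)$.
\end{prop}
\begin{proof}
We use notation \ref{fibers} with $k=\Q$, and work with non-unital commutative differential graded $\Q$-algebras. The fiber $I$ is such an algebra, and $\Phi^\Q(Y)\simeq\Map(\widetilde C^*(Y),I)$. Hence
$$\Om^m\Phi^\Q(Y)\simeq\Map(\widetilde C^*(Y),J),\qquad J=I\otimes\widetilde C^*(S^m).$$
For $m\geq1$ we may model $\widetilde C^*(S^m)$ by $\Q[-m]$ with zero multiplication. Then $J$ has zero multiplication as well.

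Suppose that $c\in H^n(I)$ is non-zero, for some $n\in\Z$. Apply proposition \ref{representatives} with $m$ large, such that $\Om^m\Phi(X)\simeq*$ and $N=m+n$ is odd and positive. We get $x\in\pi_m\Phi(S^N)$ for which $\eta(x)$ is an algebra map $a:\widetilde C^*(S^N)\to J$ that is non-zero on $H^N$. Choose a chain map $b:J\to\Q[-N]$ which is non-zero on the image class. Both multiplications vanish, so $b$ is an algebra map, and $ba$ is an equivalence. Thus $a$ has a left inverse.

It follows that the lower map in the commutative square
$$\xymatrix@C=4pc{\Om^NX\ar[r]^{g\mapsto\Phi(g)x}\ar[d]&\Om^m\Phi(X)\ar[d]^{\eta}\\
\Map(\widetilde C^*(X),\widetilde C^*(S^N))\ar[r]^-{a_*}&\Map(\widetilde C^*(X),J)}$$
has a left inverse. By Sullivan's theorem \cite{Sul}, the left-hand map is $\Om^N$ of the rationalization $X\to X_\Q$. The upper right corner is contractible, so $\pi_jX\otimes\Q=0$ for all $j>N$. This contradicts the hypothesis on $X$.
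\end{proof}

To assemble the primes we need the arithmetic square in a functorial form (cf.\ \cite{Man2}). For a space $Y$ of finite type and a commutative ring $\Lambda$, let $Y(\Lambda)$ be the space of maps $C^*(Y;\Z)\to\Lambda$ of $E_\infty$-algebras over $\Z$. Evaluation at points gives $Y\to Y(\Z)$. Since $C^*(Y;\Z/p^r)\simeq C^*(\widehat Y;\Z/p^r)$, evaluation at points of $\widehat Y$ gives a compatible map $Y_p\to\lim_rY(\Z/p^r)=Y(\Z_p)$. Write $\widehat\Z=\prod_p\Z_p$ and $\A=\widehat\Z\otimes\Q$, and define
$$G(Y)=\Big(\prod_pY_p\Big)\times_{Y(\A)}Y(\Q).$$
The restriction of $G$ to $\cF$ is an HM functor.

\begin{lem}\label{arithmetic}
If $Y$ is nilpotent of finite type, then the natural map $Y\to G(Y)$ is an equivalence.
\end{lem}
\begin{proof}
For $Y=K(\pi,n)$, with $\pi$ finitely generated abelian, this is the exactness of
$$0\to\pi\to(\pi\otimes\widehat\Z)\oplus(\pi\otimes\Q)\to\pi\otimes\A\to0.$$
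Each of the three functors defining $G$ preserves fibration sequences $Y'\to Y\to K(\pi,n+1)$, $n\geq1$, of nilpotent spaces of finite type, by the Eilenberg--Moore theorem. Each also takes $Y$ to the limit of its values on the Postnikov sections of $Y$, since cohomology stabilizes along the tower. The result follows by induction on a principal refinement of the Postnikov tower.
\end{proof}

\begin{thm}\label{integral rigidity}
Let $X$ be a rationally hyperbolic simply connected finite complex. Every $X$-equivalence $u:L\to L'$ induces an equivalence $\Nat(L',G)\to\Nat(L,G)$.
\end{thm}
\begin{proof}
The reduced rational homology of $X$ is non-zero, so $X$ is a test complex at every prime. Theorem \ref{p rigidity} gives the statement with $(-)_p$ in place of $G$. If $\Lambda$ is a $\Q$-algebra, then \eqref{presentation} gives $\Nat(L,(-)(\Lambda))\simeq\Map_{E_\infty}(C^*(L;\Q),\Lambda)$. So proposition \ref{rational rigidity} gives the statement for $(-)(\Q)$ and $(-)(\A)$. The functor $G$ is a limit of these.
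\end{proof}

The inclusion $\cF\to\cS$ is the initial HM functor $h_*$, so every HM functor comes with a natural map $K\to L(K)$. The next statement requires no idempotence of $L$.

\begin{cor}\label{retract}
Let $X$ be a simply connected test complex, and let $L$ be an HM functor such that $\pi_jX\to\pi_jL(X)$ is bijective for all large $j$. Then the completion maps $K\to K_p$ of finite complexes factor naturally through $L(K)$, and the space of such factorizations is contractible. If $X$ is rationally hyperbolic, then every nilpotent finite complex $K$ is naturally a retract of $L(K)$.
\end{cor}
\begin{proof}
The map $h_*\to L$ is an $X$-equivalence. Apply theorem \ref{p rigidity} for the first statement, and theorem \ref{integral rigidity} with lemma \ref{arithmetic} for the second.
\end{proof}

\section{Duality}\label{duality}
For $X\in\cT$, we now write $\cT_X$ for the full subcategory of $\cT$ on the powers of $X$. If $\cT=\cF$, this is the category of definition \ref{algebra}. If $\cT=\cF_p$ and $X$ is simply connected, it is the category attached there to the space $X_p$, because $\Map((X_p)^n,X_p)\simeq\Map(X^n,X_p)$.

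\begin{lem}\label{approximation}
For $K,X\in\cT$, the canonical map
$$L:=\colim_{K\to X^n}h_{X^n}\longrightarrow h_K$$
is a map of HM functors, and $L(X)\to h_K(X)$ is an equivalence.
\end{lem}
\begin{proof}
The category of objects of $\cT_X$ under $K$ has finite products. The colimit is over its opposite, so it is sifted, and the pointwise colimit is an HM functor. Since $\cT_X$ is full, the restriction of the map to $\cT_X$ is the canonical presentation of the functor $h_K|_{\cT_X}$ as a colimit of corepresentables.
\end{proof}

We can now prove theorem A, in a form which allows $X$ to have a fundamental group. By example \ref{aspherical}, its hypothesis on $X$ is necessary.

\begin{thm}\label{p duality}
Let $X$ be a test complex. For every finite complex $K$, the map
$$K_p\longrightarrow\lim_{K\to X^n}(X_p)^n$$
is an equivalence, where the limit is indexed by maps in $\cF_p$. If $X$ is simply connected, the same holds for the limit indexed by maps in $\cF$.
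\end{thm}
\begin{proof}
The map is obtained by applying $\Nat(-,(-)_p)$ to the $X$-equivalence of lemma \ref{approximation}. It is an equivalence by theorem \ref{p rigidity} and \eqref{points}.
\end{proof}

For simply connected $X$, the first of these limits is $\Alg_{X_p}((X_p)^K,X_p)$. If $K$ is nilpotent, then $(X_p)^{K_p}\simeq(X_p)^K$. Together with remark \ref{first remarks}(a), this proves theorem A.

\begin{thm}[Theorem B]\label{integral duality}
For a simply connected finite complex $X$, the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $X$ is rationally hyperbolic;
\item every nilpotent finite complex is $X$-reflexive;
\item the functor $K\mapsto X^K$ is fully faithful on nilpotent finite complexes;
\item the smallest class of spaces which contains $X$ and is closed under limits contains all simply connected spheres.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (i). Theorem \ref{integral rigidity} and lemma \ref{approximation} give
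$$G(K)\simeq\lim_{K\to X^n}G(X^n),$$
and (ii) follows from lemma \ref{arithmetic}. Conditions (ii) and (iii) are equivalent by remark \ref{first remarks}(a), taking $K'=*$ for the converse. Clearly (ii) implies (iv).

Suppose that (i) fails. Choose $j\geq2$ such that $\pi_iX$ is finite for $i\geq j$, and let $M$ be a Moore space with $H_jM=\Q$. Both $\mathrm{Hom}(\Q,-)$ and $\mathrm{Ext}(\Q,-)$ vanish on finite abelian groups, so $\Map_*(M,X)\simeq*$. Every space in the class of (iv) is therefore $M$-null. But $[M,S^{j+1}]=\mathrm{Ext}(\Q,\Z)\neq0$, so (iv) fails.
\end{proof}

\begin{rem}
We have not characterized the $X$-algebras of the form $X^K$. Nor do we know whether the monoid of self-maps of $X$ can replace $\cT_X$. Operations in several variables were needed to make the colimit in lemma \ref{approximation} sifted.
\end{rem}

\section{Towers of normal maps}\label{towers}
We restate theorem D, with a bound on the number of loops.

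\begin{thm}\label{tower}
Let $X$ be a simply connected test complex, $K'\to K$ a map of finite complexes, and $s\geq1$. There is a tower $\cdots\to Z_1\to Z_0=K_p$ under $K'_p$ such that $K'_p\simeq\lim Z_i$, and $Z_{i+1}$ is the fiber of a map $Z_i\to\Om^{j_i}X_p$ with $j_i\geq s$. If $X$ is rationally hyperbolic and $K,K'$ are nilpotent, the same holds without completion.
\end{thm}
\begin{proof}
We work in $\HM(\cF)$. The base point of $X$ gives $h_X\to h_*$. Put $M_0=h_X$ and $M_{j+1}=h_*\sqcup_{M_j}h_*$, so that $\Nat(M_j,L)\simeq\Om^jL(X)$.

We construct a sequence $h_K=L_0\to L_1\to\cdots$ over $h_{K'}$. Let $\Phi_i$ be the fiber of $L_i\to h_{K'}$. An element $y\in\pi_j\Phi_i(X)$ is represented by a commutative square
$$\xymatrix{M_j\ar[r]\ar[d]&L_i\ar[d]\\h_*\ar[r]&h_{K'}.}$$
If we let $L_{i+1}=L_i\sqcup_{M_j}h_*$, then $y$ maps to zero in $\pi_j\Phi_{i+1}(X)$.

At each stage there are only countably many such elements. Indeed, call an HM functor countable if its values are homotopy equivalent to countable CW complexes. The category $\cF$ has countably many equivalence classes of objects, and each $h_F$ is countable. The coproduct of countable functors $L$ and $L'$ is the pointwise colimit of the $h_{F\times F'}$ over the essentially countable category $(\el L\times\el L')^{op}$, so it is countable. A pushout is the pointwise realization of a bar construction made of finite coproducts. Hence all $M_j$ and $L_i$ are countable.

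By a diagonal enumeration we can therefore choose one element at each stage, of degree $j_i\geq s$, so that every element of every $\pi_j\Phi_i(X)$ with $j\geq s$ eventually maps to zero. Sequential colimits are pointwise, so $\colim L_i\to h_{K'}$ is an $X$-equivalence.

Put $Z_i=\Nat(L_i,(-)_p)$. The pushout defining $L_{i+1}$ exhibits $Z_{i+1}$ as the fiber of a map $Z_i\to\Om^{j_i}X_p$, and $K'_p\simeq\lim Z_i$ by theorem \ref{p rigidity}. For the last statement put $Z_i=\Nat(L_i,G)$, and use theorem \ref{integral rigidity} and lemma \ref{arithmetic}.
\end{proof}

A loop map is \emph{homotopy normal} \cite{Pre} if its connected delooping is the fiber inclusion of a map to a connected space $W$. Its homotopy quotient is then the loop space $\Om W$.

\begin{cor}
Let $X$ be a simply connected test complex and $K'\to K$ a pointed map of connected finite complexes. Then $\Om K'_p\to\Om K_p$ is the limit of a tower of homotopy normal maps, each of whose quotients is a union of components of an iterated loop space of $X_p$.
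\end{cor}
\begin{proof}
The spaces $Z_i$ and the maps $Z_i\to\Om^{j_i}X_p$ are pointed by means of $K'$. Let $W_i$ be the connected cover of the base component of $\Om^{j_i}X_p$ which corresponds to the image of $\pi_1Z_i$. The base component of $Z_i$ lifts to $W_i$, and the fiber of the lift is the base component of $Z_{i+1}$. So $\Om Z_{i+1}\to\Om Z_i$ is homotopy normal with quotient $\Om W_i$.
\end{proof}

We end with the consequence for localization with respect to an arbitrary map.

\begin{cor}
Let $f$ be any map of spaces, and let $X$ be a simply connected test complex.
\begin{enumerate}[\upshape(a)]
\item If $\Om^sX_p$ is $f$-local for some $s\geq0$, then $K_p$ is $f$-local for every finite complex $K$.
\item If $X$ is rationally hyperbolic and $\Om^sX$ is $f$-local for some $s\geq0$, then every nilpotent finite complex is $f$-local.
\end{enumerate}
\end{cor}
\begin{proof}
Apply theorem \ref{tower} to the map $K\to*$, with all $j_i>s$. The $f$-local spaces are closed under limits, so they include each stage of the tower and its limit.
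\end{proof}

\end{document}
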